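# Angular Barriers and the Lower Bound in Lifshitz's Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a droplet of one phase of the Ising model is surrounded by the other, it is expected to shrink by curvature, so that a droplet of diameter $L$ lasts for a time of order $L^2$. This is Lifshitz's law. At zero temperature, it has been proved in two dimensions, and up to logarithmic factors in three. In four or more dimensions, there is an upper bound of $L^2(\log L)^C$, but the lower bound has remained linear, leaving the exponent undetermined. In this paper, we prove the lower bound $cL^2$ in every dimension. This shows that the exponent is 2, and it removes the logarithm from the three-dimensional lower bound. We follow the interface along lines whose angle is a parameter, which we tune at each point of a shrinking barrier. A separate argument gives the lower bound $cL^2$ for the mixing time with plus boundary conditions at every positive temperature below the critical one.

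## 1. Introduction

The motion of interfaces governs how a ferromagnet relaxes at low temperature. Lifshitz (1962) argued that an interface moves at a speed proportional to its curvature, which implies that a droplet of diameter $L$ vanishes after a time of order $L^2$. For the Glauber dynamics of the Ising model, the same order is conjectured for the mixing time in a cube with plus boundary conditions (see Caputo et al. 2011; Lubetzky et al. 2013).

Most progress has been made at zero temperature. In dimension $d=2$, Chayes et al. (1995) and Fontes et al. (2002) obtain the order $L^2$, and Lacoin et al. (2014) identify the limiting motion. For $d=3$, Caputo et al. (2011) place the lifetime of a cube between $cL^2/\log L$ and $L^2(\log L)^C$. Lacoin (2013) extends their upper bound to all $d\ge4$. In these dimensions, the best lower bound of which we are aware is the linear one that follows from the finite speed of propagation.

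Less is known at fixed positive temperature. Up to logarithmic factors, Bodineau and Martinelli (2002) show that the logarithmic Sobolev constant is at least $L^2$, and that, for $d=2$, the inverse spectral gap is at least $L$. These results do not give a quadratic lower bound for mixing in total variation.

In this paper, we prove the lower bound in Lifshitz's law, without logarithmic loss, in every dimension and at every temperature below the critical one. Our zero-temperature construction resembles a proposal of Taylor and Meng (2023). To average distribution functions, they intersect the graphs with parallel lines that lie between the horizontal and the vertical. Any such line meets a monotone graph once, and so the angle can be treated as a parameter to be optimized. A similar freedom exists for the locally monotone boundary of a zero-temperature droplet. We do not average several curves, and, unlike them, we let the angle vary from point to point. This is what allows the argument to reach the places where the boundary stops being monotone.

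Two other ingredients are established methods. Shrinking barriers are used to obtain upper bounds by Caputo et al. (2011, 2012) and Lacoin (2013). Our estimate of the local speed is of the type introduced by Varopoulos (1985) and Carne (1985), and we prove it with the forward and backward martingales of Lyons and Zheng (1988).

Section 2 describes the dynamics and monotone interfaces. Section 3 introduces the barrier and the choice of angle. Section 4 gives our results for zero temperature, and Section 5 treats positive temperatures. Section 6 concludes. The proofs are collected in Appendix A.

## 2. Droplets and Monotone Interfaces

### 2.1. The Dynamics

Throughout, $d\ge2$ is fixed, and $Q_L=[-L,L]^d\cap\mathbb Z^d$. Each site carries a spin $\pm1$ and an independent Poisson clock of rate 1. When its clock rings, the spin is set to $+1$ with probability $(1+e^{-2\beta h})^{-1}$, and otherwise to $-1$. Here $h$ is the sum of the $2d$ neighboring spins and $\beta$ is the inverse temperature. At zero temperature, $\beta=\infty$, the spin follows the majority of its neighbors, with ties settled by a fair coin.

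We construct all processes from the same clocks and the same uniform random variables. This coupling is monotone: if the initial and boundary spins of one process are below those of another, the order persists.

Until Section 5, we take $\beta=\infty$. We write $D_t$ for the set of minus spins at time $t$, and call it the *droplet*. If $D_0=Q_L$, then $D_t\subseteq Q_L$ for all $t$, because a site outside the cube has at most one neighbor inside it. The *lifetime* $T_L$ is the first time at which this droplet is empty.

### 2.2. The Box Process

For $y,z\in\mathbb Z^d$ with $a_i=z_i-y_i\ge1$, consider the box
$$R=\prod_{i=1}^d\{y_i+1,\dots,z_i\}.$$
Its $i$th *inner face* is the set obtained by replacing the $i$th factor with $\{y_i\}$, and its $i$th *outer face* is obtained by replacing that factor with $\{z_i+1\}$. The *box process* is the dynamics in $R$, started from all minus, with the inner faces held at minus and the outer faces held at plus.

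In this process, the minus spins always form a down-set of $R$ for the coordinatewise order. Indeed, in such a configuration, a minus site has $d$ minus neighbors below it, and a plus site has $d$ plus neighbors above it. Hence, only maximal minus sites and minimal plus sites can flip, and each does so at rate $1/2$. The rates are symmetric, and so the uniform distribution on down-sets is reversible.

### 2.3. Is One Direction Enough?

For $d=2$, a monotone interface viewed at $45^\circ$ is an exclusion process (see Rost 1981). For $d=3$, the view along the main diagonal gives a lozenge tiling. In higher dimensions, the diagonal view is still available, but no exact solution is known (see Lammers 2021).

A further difficulty is that a droplet is monotone only locally. Where its boundary is parallel to a coordinate axis, whole rows of spins disappear, and these transitions cannot be reversed. Near such places, a box on which the boundary can be controlled has to be long and thin. We therefore let the direction of its diagonal change with the position.

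## 3. Angular Barriers

### 3.1. The Barrier

Let $\varepsilon>0$ be a small constant, depending only on $d$. We define
$$\phi(x)=\sum_{i=1}^d x_i^4,\qquad B_t=\left\{x\in\mathbb Z^d:\ \phi(x)\le\frac{L^4}{2}-\frac{tL^2}{\varepsilon}\right\},\qquad 0\le t\le T=\frac{\varepsilon L^2}{2}.\tag{1}$$
The barrier $B_t$ decreases with $t$, lies in $Q_L$, and contains the origin. Our aim is to show that the droplet contains it at all times up to $T$.

### 3.2. Choosing the Angle

By the symmetries of the lattice, it is enough to consider sites with $0\le x_1\le\dots\le x_d\le L$. Write $\ell=x_1$, and suppose that $\ell\ge20$. With $\eta=1/(100d)$, we define the direction $w$ and the box $R_x$ by
$$w_i=\frac{\eta\ell^4}{x_i^3},\qquad z_i=x_i+\lfloor w_i\rfloor,\qquad y_i=x_i-\lceil 2dw_i\rceil.\tag{2}$$
Up to rounding, the diagonal of $R_x$ is the angled segment from $x-2dw$ to $x+w$. The site $x$ is a weighted average of its two ends, with weights that do not depend on the angle. Proposition 1 records the properties of this choice.

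**Proposition 1.** *Let $\gamma=(3d)^{-d}$.*

*(a) On $R_x$ we have $\phi\le\phi(x)+\ell^4/20$, and on each inner face we have $\phi\le\phi(x)$.*

*(b) If $x$ is plus in the box process on $R_x$, then at least $\gamma|R_x|$ sites of $R_x$ are plus.*

*(c) The side $a_1$ is a longest side, $\eta\ell\le a_1\le\ell$, and $a_2\ge\max(1,\eta\ell^4/L^3)$.*

Part (a) says that the box belonged to the barrier a short time earlier, and that its inner faces still belong to it. Part (b) converts motion along the angled line into a loss of volume, with the same constant for every angle.

### 3.3. Interpretation through a Link Function

The products $w_ix_i^3$ in (2) are all equal. Hence, after the link function $s\mapsto s^4$ is applied to each coordinate, $w$ points along the main diagonal. In the original coordinates, $w$ is diagonal when the $x_i$ are equal, and turns toward the first axis as $x_1/x_2$ decreases.

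## 4. Theoretical Results

In this section, we bound the speed of the interface, first at a general angle and then in the horizontal limit. We then state the result for the droplet.

### 4.1. The Speed of a Reversible Process

For a finite Markov chain with rates $q$, and a real function $f$ on its states, let
$$\Gamma_f(\sigma)=\sum_{\sigma'}q(\sigma,\sigma')\big(f(\sigma')-f(\sigma)\big)^2.$$
Lemma 1 is the form of the Varopoulos–Carne bound that we need.

**Lemma 1.** *Let $(X_t)$ be stationary and reversible with law $\mu$. Let $\lambda>0$, and suppose that no transition changes $\lambda f$ by more than 1. Then, for all $t,v\ge0$,*
$$\mathbb P\big(f(X_t)-f(X_0)\ge v\big)\le e^{-\lambda v/2}\Big(\mathbb E_\mu\, e^{\lambda^2t\Gamma_f}\Big)^{1/2}.$$

### 4.2. Motion at an Angle

Consider a box with longest side $a_1$. Let $S=a_2\cdots a_d$, and define $\theta\in(0^\circ,45^\circ]$ by $\tan\theta=a_2/a_1$.

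**Proposition 2.** *Let $0<\gamma\le1$ and $t\ge a_1$. The probability that the box process has at least $\gamma|R|$ plus spins at some time in $[0,t]$ is at most*
$$6St\,\exp\left\{S\left[\log(6\cot\theta)-\frac{\gamma^2a_1^2}{16t}\right]\right\}.$$

Thus, moving a fixed fraction of the way along the diagonal takes a time of order at least $a_1^2/\log(6\cot\theta)$. A shallow angle costs only a logarithm.

This explains the fourth power in (1). For $R_x$, the time just obtained is of order at least $\ell^2/\log(2L/\ell)$. By Proposition 1(a), the barrier requires only a time of order $\varepsilon\ell^2(\ell/L)^2$. The factor $(\ell/L)^2$ absorbs the logarithm uniformly in $\ell$.

### 4.3. Horizontal Motion

For sites very close to a coordinate hyperplane, we replace the angled box with the tube
$$U_{x,n}=\{x_1-n,\dots,x_1+n\}\times\prod_{i=2}^d\{x_i-1,x_i\}.$$

**Proposition 3.** *For each $x$, $n\ge1$ and $s\ge0$, the probability that $U_{x,n}\subseteq D_s$ and that $x$ becomes plus during $[s,s+2]$ is at most $2\cdot2^{d(n+1)}/(n+1)!$.*

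The proposition assumes nothing about the spins outside the tube. This matters because, on a coordinate hyperplane, the barrier has no room for an inner face.

### 4.4. The Lifetime of a Droplet

Propositions 1 to 3 lead to our main result.

**Theorem 1.** *Let $d\ge2$ and $\beta=\infty$. There is a constant $c=c(d)>0$ such that, for all sufficiently large $L$ and every initial configuration with $D_0\supseteq Q_L$,*
$$\mathbb P\big(0\in D_t\text{ for all }t\le cL^2\big)\ge1-e^{-c\sqrt L}.$$

As the spins outside $Q_L$ are arbitrary, the theorem shows that neither phase can advance into a pure region of the other faster than diffusively.

It is known that $\mathbb P(T_L\le L^2(\log L)^C)\to1$ for a suitable constant $C$. This is due to Fontes et al. (2002) for $d=2$, Caputo et al. (2011) for $d=3$, and Lacoin (2013) for $d\ge4$. Together with Theorem 1, it determines the exponent.

**Corollary 1.** *For every $d\ge2$, with probability tending to 1,*
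$$cL^2\le T_L\le L^2(\log L)^C.$$
*In particular, $\log T_L/\log L\to2$ in probability.*

## 5. An Additional Result for Positive Temperatures

We now fix $\beta_c<\beta<\infty$, where $\beta_c$ is the critical value. Let $\mu^+$ and $\mu^-$ be the Gibbs measures in $Q_L$ with plus and minus boundary conditions. We run the dynamics with the plus boundary condition. It is reversible for $\mu^+$, so no barrier is needed. The difficulty is instead that the bulk spins fluctuate, which makes $\Gamma_f$ of order $L^d$ when $f$ is the magnetization.

### 5.1. A Statistic that Ignores the Bulk

A *cell* of side $K$ is a set $Kv+\{0,\dots,K-1\}^d$ with $v\in\mathbb Z^d$. We use the following consequence of the coarse graining of Pisztora (1996). Its validity for all $\beta>\beta_c$ is due to Bodineau (2005, 2006) for $d\ge3$, and to Couronné and Messikh (2004) for $d=2$. Bodineau et al. (2000) give the formulation in terms of phase labels.

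**Coarse-graining theorem.** *There is $m=m(d,\beta)>0$ such that, for each $p>0$, there is a $K$ with the following property. For all large $L$, on an extension of the probability space of $\mu^+$, the cells of side $K$ in $Q_{L/2}$ can be labeled good or bad so that:*

*(i) any $k$ given cells are all bad with probability at most $p^k$;*

*(ii) the average spin on a good cell has absolute value at least $m$;*

*(iii) the averages on two good cells that share a face have the same sign.*

Bodineau and Martinelli (2002) use a coarse-grained test function, and lose logarithmic factors. We avoid the loss by filtering the magnetization at a sequence of scales. The hierarchy of defects in our proof is in the spirit of the sparse error sets of Gács (2001).

**Lemma 2.** *There is a constant $C_1=C_1(d,\beta)$ such that, for all large $L$, there are a number $V\ge L^d/2$ and an odd, increasing function $f$ of the spins in $Q_L$ for which:*

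*(a) flipping one spin changes $f$ by at most $C_1$;*

*(b) $\mathbb E_{\mu^+}e^{\Gamma_f/C_1}\le e^{C_1L^{d-1}}$;*

*(c) $\mu^+(f=V)\to1$ as $L\to\infty$.*

### 5.2. The Mixing Time

Applying Lemma 1 to this statistic gives Theorem 2.

**Theorem 2.** *Let $d\ge2$ and $\beta_c<\beta<\infty$. Let $\nu_t$ be the law at time $t$ of the dynamics in $Q_L$, with plus boundary condition, started from all minus. There is a constant $c=c(d,\beta)>0$ such that*
$$\inf_{t\le cL^2}\|\nu_t-\mu^+\|_{\mathrm{TV}}\to1\qquad\text{as }L\to\infty.$$
*In particular, the mixing time is at least $cL^2$ for all large $L$.*

## 6. Summary and Concluding Remarks

We have proved the lower bound in Lifshitz's law for every $d\ge2$ and every $\beta\in(\beta_c,\infty]$. At zero temperature, the proof follows the interface along an angle that is adapted to the local slope of a barrier, and it needs no exact solution of the interface model. With the known upper bounds, it shows that the zero-temperature lifetime has exponent 2 in all dimensions.

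We have not improved the upper bounds. Our results do not remove the logarithmic factors from the upper bound at zero temperature for $d\ge3$, and they give no upper bound at positive temperature.

## Appendix A. Proofs

### Proof of Proposition 1

Since $x_i\ge\ell$, we have $w_i\le\eta x_i$. Hence $z_i\le1.01x_i$. As $x_i\ge20$, we also have $\lceil2dw_i\rceil\le x_i/50+1\le x_i/10$, so that $y_i\ge0.9x_i>0$. The mean value theorem gives
$$z_i^4-x_i^4\le4z_i^3w_i\le5\eta\ell^4,\qquad x_i^4-y_i^4\ge4y_i^3\cdot2dw_i\ge5d\eta\ell^4.$$
The function $\phi$ is increasing on the positive orthant. On $R_x$, it is therefore at most $\phi(x)+5d\eta\ell^4=\phi(x)+\ell^4/20$. On an inner face, it is at most $\phi(x)+5(d-1)\eta\ell^4-5d\eta\ell^4$. This proves (a).

Let $m_i=z_i-x_i+1=\lfloor w_i\rfloor+1$. Then
$$\max(1,w_i)\le m_i\le a_i\le(2d+1)m_i\le3dm_i.$$
The plus spins form an up-set of $R_x$. If it contains $x$, it has at least $\prod_im_i\ge\gamma|R_x|$ elements, which proves (b).

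The side $a_i$ is a nondecreasing function of $w_i$, and $w_1=\eta\ell$ is the largest of the $w_i$. Also, $a_1\le\eta\ell+\ell/10\le\ell$ and $w_2\ge\eta\ell^4/L^3$. With the last display, this proves (c). ∎

### Proof of Lemma 1

We may assume $t>0$. Let $Y=f(X_t)-f(X_0)$, and let
$$I_\pm=\int_0^t\sum_{\sigma}q(X_s,\sigma)\Big(e^{\pm\lambda(f(\sigma)-f(X_s))}-1\Big)\,ds.$$
The exponential martingale of $\lambda f$ gives $\mathbb Ee^{\lambda Y-I_+}=1$. The reversed path has the same law as the original path. Applying the martingale of $-\lambda f$ to it gives $\mathbb Ee^{\lambda Y-I_-}=1$.

Put $I=\int_0^t\Gamma_f(X_s)\,ds$. As $\cosh u-1\le u^2$ for $|u|\le1$, we have $(I_++I_-)/2\le\lambda^2I$. The Cauchy–Schwarz inequality therefore gives $\mathbb Ee^{\lambda Y-\lambda^2I}\le1$. A second application gives
$$\mathbb Ee^{\lambda Y/2}\le\big(\mathbb Ee^{\lambda^2I}\big)^{1/2}.$$
By Jensen's inequality in the time variable and stationarity, $\mathbb Ee^{\lambda^2I}\le\mathbb E_\mu e^{\lambda^2t\Gamma_f}$. Markov's inequality completes the proof. ∎

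### Proof of Proposition 2

A down-set is determined by its $S/a_2$ sections parallel to the first two axes, and each section is described by a lattice path. The number $Z$ of states thus satisfies
$$Z\le\binom{a_1+a_2}{a_2}^{S/a_2}\le\left(\frac{e(a_1+a_2)}{a_2}\right)^S\le(6\cot\theta)^S.$$
Each of the $S$ rows parallel to the first axis has at most two sites that can flip, each at rate $1/2$. The total jump rate is therefore at most $S$. If $f$ is the number of plus spins, then $\Gamma_f\le S$.

Let $v=\gamma a_1S$ and $\lambda=\gamma a_1/(4t)\le1$. The all-minus state has stationary probability $1/Z$. For the process started there, and for $s\le2t$, Lemma 1 gives
$$\mathbb P(f(X_s)\ge v)\le Z\exp\Big(-\frac{\lambda v}{2}+\lambda^2tS\Big)=Z\exp\Big(-\frac{\gamma^2a_1^2S}{16t}\Big).\tag{3}$$

Let $H$ be the event that $f$ reaches $v$ by time $t$. After the hitting time, with conditional probability at least $1/e$, there is no jump for a further time $1/S\le t$. Hence
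$$\frac{\mathbb P(H)}{eS}\le\int_0^{2t}\mathbb P(f(X_s)\ge v)\,ds.$$
The result follows from (3) and $2e\le6$. ∎

### Proof of Proposition 3

Suppose that the tube is all minus at time $s$. Divide it into $2n+1$ cross-sections according to the first coordinate. Say that a section is *broken* from the first time after $s$ at which one of its spins flips.

Consider a section that is not at an end. While it and its two neighbors are unbroken, each of its sites has at least $(d-1)+2=d+1$ minus neighbors, and cannot flip. Hence, it can break only after an adjacent section has broken.

Trace these breaking times backward from the section containing $x$. The times strictly decrease, so no section is repeated, and we arrive at one end. Thus, if $x$ flips by time $s+2$, clocks ring in order in the $n+1$ sections from that end to the middle.

The clocks in each section have total rate $2^{d-1}$. For a given end, the probability of such a sequence within time 2 is at most $(2\cdot2^{d-1})^{n+1}/(n+1)!$. There are two ends. ∎

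### Proof of Theorem 1

By monotonicity, we may take $D_0=Q_L$. We take $\varepsilon\le1/17$, to be fixed in Step 3, and $L$ large.

*Step 1: a region and a delay for each site.* Let $x\in B_0$. We describe the construction for $0\le x_1\le\dots\le x_d$, and use the lattice symmetries otherwise.

- If $\ell=x_1\le\sqrt L$, the region of $x$ is $U_{x,n}$ with $n=\lceil\sqrt L\rceil$, and we put $\Delta_x=17L^2$.
- If $\ell>\sqrt L$, the region is $R_x$, and we put $\Delta_x=\ell^4/20$.

In both cases,
$$\phi\le\phi(x)+\Delta_x\quad\text{on the region of }x.\tag{4}$$
For the tube, this holds because $\phi\le\phi(x)+(2n)^4+d$ there. For the box, it is Proposition 1(a). As $\phi(x)+\Delta_x\le L^4$, every region lies in $Q_L$. We define the delay $\tau_x=\varepsilon\Delta_x/L^2$.

For each integer $s\in[0,T]$, we define an event $E_{x,s}$. For a tube, it is the event in Proposition 3. For a box, it is the event that the box process on $R_x$, started at time $s$, makes $x$ plus by time $s+\tau_x+1$.

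*Step 2: the first failure of the barrier.* Suppose that $B_u\not\subseteq D_u$ for some $u\le T$. The barrier decreases, and the droplet makes finitely many jumps. There is therefore a first such time $t>0$, at which a site $x\in B_t$ flips to plus.

Put $s=\max(0,\lfloor t-\tau_x\rfloor)$, so that $s<t\le s+\tau_x+1$. The region of $x$ is all minus at time $s$. If $s=0$, this holds because the region lies in $Q_L$. If $s>0$, then $s\le t-\tau_x$, and (1) and (4) show that the region lies in $B_s\subseteq D_s$.

If the region is a tube, then $\tau_x=17\varepsilon\le1$, so $E_{x,s}$ occurs.

If the region is a box, Proposition 1(a) shows that its inner faces lie in $B_t$. They are therefore minus throughout $[s,t)$. By monotonicity, the droplet contains the minus spins of the box process started at $s$, up to and including time $t$. Hence $x$ is plus in the box process at time $t$, and again $E_{x,s}$ occurs.

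We conclude that
$$\mathbb P(B_u\not\subseteq D_u\text{ for some }u\le T)\le\sum_{x,s}\mathbb P(E_{x,s}),\tag{5}$$
where the sum has at most $(2L+1)^d(T+1)$ terms.

*Step 3: bounding each term.* For a tube, Proposition 3 gives $\mathbb P(E_{x,s})\le e^{-\sqrt L}$ for large $L$.

For a box, we apply Proposition 2 over the time $t^*=a_1+\tau_x\ge\tau_x+1$. Write $r=L/\ell\ge1$ and $W=\gamma^2a_1^2/(16t^*)$. We have $a_1\ge\eta\ell$ and $\tau_x\le\varepsilon\ell^4/L^2$, and so
$$W\ge\frac{\gamma^2}{32}\min\Big(a_1,\frac{a_1^2}{\tau_x}\Big)\ge c_0\min\Big(\ell,\frac{r^2}{\varepsilon}\Big),\qquad c_0=\frac{\gamma^2\eta^2}{32}.$$
Proposition 1(c) also gives
$$\cot\theta\le\min(\ell,\ r^3/\eta),\qquad S\ge a_2\ge\max(1,\ \eta L/r^4).$$

We now fix $\varepsilon=\varepsilon(d)$ so small that $c_0r^2/\varepsilon\ge2\log(6r^3/\eta)$ for all $r\ge1$. As $\ell>\sqrt L$, we also have $c_0\ell\ge2\log(6\ell)$ for large $L$. Therefore $W\ge2\log(6\cot\theta)$, and Proposition 2 yields
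$$\mathbb P(E_{x,s})\le6St^*e^{-SW/2}.$$

Finally, $S\ell\ge\sqrt L$ and $Sr^2\ge\max(r^2,\eta L/r^2)\ge\sqrt{\eta L}$. Hence $SW\ge c_0\sqrt{\eta L}$. The factor $6St^*$ is at most $12L^{d+1}$.

The right side of (5) is thus at most $e^{-c\sqrt L}$ for some $c>0$ and all large $L$. The origin lies in $B_u$ for every $u\le\varepsilon L^2/2$, and the theorem follows after decreasing $c$. ∎

### Proof of Lemma 2

*Step 1: the statistic.* We choose $p$ in Step 3, depending only on $d$, and take $K$ from the coarse-graining theorem. The blocks of level 0 are the cells. For $j\ge1$, let $b_j=j+2$, and tile the lattice by cubic blocks of level $j$, each made of $b_j^d$ blocks of level $j-1$, called its children.

Let $J$ be the first level at which the side is at least $\sqrt L$. The side at level $j$ is $K(j+2)!/2$. Hence $J=O(\log L)$, $2^J/\log L\to\infty$, and the side at level $J$ is $o(L)$. The *top blocks* are the blocks of level $J$ contained in $Q_{L/2}$. They form a rectangular array, their total volume $V$ is at least $L^d/2$ for large $L$, and their number is $N=O(L^{d/2})=O(L^{d-1})$. We consider only these blocks and their descendants.

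Let $\chi(u)=\max(-1,\min(u,1))$ and $\alpha_j=(1-4b_j^{-d})^{-1}$. As $d\ge2$, the product $\alpha=\prod_{j\ge1}\alpha_j$ is finite. For a cell $G$ with average spin $\bar\sigma_G$, put $u_G=\chi(\bar\sigma_G/m)$. For a block $G$ of level $j\ge1$, put
$$u_G=\chi\Big(\alpha_jb_j^{-d}\sum_{G'\text{ child of }G}u_{G'}\Big).$$
We define $f=\sum_{G\text{ top}}|G|\,u_G$, which is odd and increasing.

A spin flip changes $|G|u_G$ by at most $2/m$ at level 0. Passing to level $j$ multiplies this bound by $\alpha_j$. The change in $f$ is thus at most $2\alpha/m$, which proves (a).

*Step 2: defects.* Call a cell *defective* if it is bad. Call a block of higher level defective if at least two of its children are defective. All other blocks are *sound*.

We claim that a sound block has value $u_G=\pm1$, and that two sound blocks of the same level that share a face have the same value. At level 0, this follows from (ii) and (iii).

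Suppose that the claim holds at level $j-1$, and let $G$ be sound of level $j$. Its sound children form a grid of side $b_j\ge3$ with at most one vertex removed. This set is connected, so these children have a common value. Even if one further child is changed arbitrarily, the average over all children has the same sign as this value, and absolute value at least $1-4b_j^{-d}$. Hence $u_G$ equals the common value, and is unaffected by a change to any one child.

If two sound blocks share a face, there are $b_j^{d-1}\ge3$ disjoint pairs of adjacent children across it. At least one pair consists of two sound children, so the values of the two blocks agree. This proves the claim.

It follows that flipping a spin can change $f$ only if all the blocks of levels $1,\dots,J$ that contain it are defective. Let $\mathcal F$ be the family of blocks of levels $1,\dots,J$ that are defective and have only defective ancestors. Let $M$ be the number of its blocks of level 1. The flip rates are at most 1, and so
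$$\Gamma_f\le(3K)^d(2\alpha/m)^2M.\tag{6}$$

*Step 3: the exponential moment.* By (i) and a union bound over pairs of children, any $k$ given blocks of level $j$ are all defective with probability at most $p_j^k$, where $p_0=p$ and $p_j=b_j^{2d}p_{j-1}^2$. We have
$$2^{-j}\log p_j\le\log p+2d\sum_{i\ge1}2^{-i}\log b_i.$$
For any $\kappa$, we can therefore choose $p$ so that $p_j\le e^{-\kappa2^j}$ for all $j$. We do this for a value of $\kappa$ such that
$$\kappa2^{j-1}j^{-2}\ge b_j^d+j+1\qquad\text{for all }j\ge1.$$

Consider the possible values of $\mathcal F$ that have $n_j$ blocks of level $j$ for each $j$. Such a family is specified by choosing a set of top blocks, and then a set of children for each chosen block. There are thus at most $2^N\prod_j2^{b_j^dn_j}$ of them. As $\sum_jj^{-2}\le2$, each has probability at most
$$\exp\Big(-\kappa\max_j2^jn_j\Big)\le\exp\Big(-\kappa\sum_j2^{j-1}j^{-2}n_j\Big).$$
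Since $M=n_1$, summing over $n_1,\dots,n_J$ gives
$$\mathbb Ee^M\le2^N\prod_{j\ge1}\sum_{n\ge0}e^{-jn}\le3\cdot2^N.$$
With (6) and $N=O(L^{d-1})$, this proves (b) for a sufficiently large $C_1$.

*Step 4: the typical value.* As $2^J/\log L\to\infty$, we have $Np_J\to0$. With probability tending to 1, all the top blocks are therefore sound. They then have a common value, so that $f=\pm V$.

On this event, the proportion of cells that are sound and have only sound ancestors is at least
$$\prod_{j\ge1}(1-b_j^{-d})\ge\prod_{b\ge3}(1-b^{-2})=\frac23.$$
These cells have the same value as the top blocks. Hence, if $f=-V$, the average $\bar u$ of $u_G$ over the cells is at most $-1/3$.

The function $\bar u$ is increasing, and $\mu^+$ stochastically dominates the infinite-volume plus state. Under that state, which is mixing, $\bar u$ converges in probability to the mean of $u_G$ for a single cell. This mean is nonnegative, because $u_G$ is odd and increasing, and the plus state dominates its image under spin reversal. Thus $\mu^+(\bar u\le-1/3)\to0$, which proves (c). ∎

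### Proof of Theorem 2

Take $f$ and $V$ from Lemma 2, and write $\mathbb P_\mu$ for the dynamics with plus boundary condition and initial law $\mu$. As $f$ is increasing, monotonicity gives
$$\nu_t(f\ge0)\le\mathbb P_{\mu^-}(f(X_t)\ge0).$$
As $f$ is odd, Lemma 2(c) gives $\mu^-(f=-V)\to1$.

The measures $\mu^+$ and $\mu^-$ have the same normalizing constant, and their energies differ only through the $2d(2L+1)^{d-1}$ boundary edges. Hence $\mu^-\le e^{C_2L^{d-1}}\mu^+$ pointwise, for a constant $C_2=C_2(d,\beta)$. It follows that
$$\nu_t(f\ge0)\le o(1)+e^{C_2L^{d-1}}\,\mathbb P_{\mu^+}\big(f(X_t)-f(X_0)\ge V\big),\tag{7}$$
where the $o(1)$ term does not depend on $t$.

Let $t\le cL^2$ and $\lambda=(C_1cL^2)^{-1/2}$. Then $\lambda^2t\le1/C_1$, and $\lambda C_1\le1$ for large $L$. By Lemmas 1 and 2, the last term in (7) is at most
$$\exp\left\{\Big(C_2+\frac{C_1}{2}-\frac{1}{4\sqrt{C_1c}}\Big)L^{d-1}\right\}.$$
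This tends to 0 if $c$ is small enough. Thus $\nu_t(f\ge0)\to0$ uniformly for $t\le cL^2$, while $\mu^+(f\ge0)\to1$. ∎
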